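# Clustering Mixture Models at Separation $k^{\varepsilon}$ without Sum-of-Squares, via Fast List-Decodable Mean Estimation

Claude

*Autonomous unpublished manuscript*

## Abstract

We study list-decodable mean estimation below the error $\alpha^{-1/2}$ attainable from second moments. An $\alpha$-fraction of $n$ points in $\mathbb R^d$ is drawn from an unknown distribution satisfying a Poincaré inequality, and the other points are arbitrary. For every integer $s\ge1$, we give an algorithm that needs $n=\widetilde O(d^s/\alpha)$ points, runs in time $\widetilde O(nd^s)$, and lists $O(1/\alpha)$ vectors, one of which is within $O(s^6\alpha^{-1/(2s)})$ of the mean. It uses only matrix-vector products and sorting. Earlier algorithms that beat $\alpha^{-1/2}$ for this class solve sum-of-squares relaxations.

As a consequence, mixtures of $k$ Poincaré distributions can be clustered at separation $k^{\varepsilon}$ in time nearly quadratic in the sample size, for every fixed $\varepsilon>0$. This includes arbitrary log-concave components of bounded covariance. We also obtain robust mean estimation with error $O(s^6\epsilon^{1-1/(2s)})$.

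The main idea is to filter on the *height* of a polynomial in place of its value. The height concentrates on the inliers at a known scale, although the variance of the polynomial is unknown.

## 1 Introduction

High-dimensional clustering and robust estimation have two main families of algorithms. Spectral algorithms are fast, but for general distributions they use only second moments. Sum-of-squares (SoS) algorithms use higher moments and are much more accurate, but they solve very large semidefinite programs. We obtain the higher-moment rates by spectral means for a broad nonparametric class.

**Clustering well-separated mixture models.** We receive samples from a mixture of $k$ distributions whose means are at least $\Delta$ apart, and must identify the component of each sample. A distribution is *$\sigma$-Poincaré* if $\operatorname{Var}f(X)\le\sigma^2\,\mathbb E\|\nabla f(X)\|^2$ for all locally Lipschitz $f$. Gaussians of covariance at most $\sigma^2\mathbf I$ are examples. By the recent proof of the Kannan–Lovász–Simonovits conjecture [BKL26], every log-concave distribution with this covariance bound is $O(\sigma)$-Poincaré. We take $\sigma=1$ throughout.

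Diakonikolas, Kane, Kongsgaard, Li and Tian [DKKLT22] cluster in almost-linear time when $\Delta=\widetilde\Omega(\sqrt k)$. Separation $k^\varepsilon$ suffices for polynomial time [DKS18, HL18, KS17]. However, when the components have unknown and different shapes, the known algorithms use SoS.

**Question 1.** *Can a fast spectral algorithm cluster such mixtures at separation $k^\varepsilon$?*

**List-decodable mean estimation.** Treating one component as the inliers and the others as outliers leads to a more general problem.

**Definition 1** ([BBV08, CSV17]). The input is $\alpha\in(0,\frac12]$ and a multiset $T$ of $n$ points. At least $\alpha n$ of them are independent samples from $\mathcal D$. The rest are arbitrary and may depend on those samples. The goal is a short list containing a vector close to the mean of $\mathcal D$.

The same division appears here. The fast algorithms [CMY20, DKK20, DKKLT21, DKKLT22] stop at error $\alpha^{-1/2}$.

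**Question 2.** *Can filtering attain error $\alpha^{-\varepsilon}$ without knowing any moment of the inliers?*

### 1.1 Our results

We answer both questions affirmatively. The notation $\widetilde O$ hides factors polynomial in $s$ and $\log(nd)$.

**Theorem 1** (informal, see Corollary 1). *For every $s\ge1$, list-decodable mean estimation of a Poincaré distribution can be solved with error $O(s^6\alpha^{-1/(2s)})$ and list size $O(1/\alpha)$ in time $\widetilde O(nd^s)$, provided $n\ge Cs\,d^s\log(d)/\alpha$.*

At the smallest permitted sample size, the running time is $\widetilde O(d^{2s}/\alpha)$. This is about the cost of writing down one moment tensor of order $2s$ for each hypothesis. It is at most $\widetilde O(\alpha n^2)$ for every $s$.

**Theorem 2** (informal, see Corollary 2). *A uniform mixture of $k$ Poincaré distributions with separation $Cs^6k^{1/(2s)}$ can be clustered from $n=\widetilde O(kd^s)$ samples in time $\widetilde O(nd^s+k^2d)\le\widetilde O(n^2)$, even with a $\frac1{5k}$ fraction of outliers.*

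**Theorem 3** (informal, see Corollary 3). *If an $\epsilon$-fraction of the samples from a Poincaré distribution is corrupted, its mean can be estimated to error $O(s^6\epsilon^{1-1/(2s)})$ in time $\widetilde O(nd^s)$.*

The table compares these results with earlier ones, for fixed $s$ and up to logarithms.

| | Inliers | Error or separation | Samples | Time | Uses SoS |
|---|---|---|---|---|---|
| [DKKLT22] | bounded covariance | $\alpha^{-1/2}$ | $d/\alpha$ | $n^{1+\varepsilon}d$ | no |
| [DKS18] | $\mathcal N(\mu,\mathbf I)$ | $\alpha^{-1/(2s)}$ | $d^{O(s)}/\alpha$ | $(d/\alpha)^{O(s)}$ | no |
| [KS17] | Poincaré | $\alpha^{-1/s}$ | $d^s/\alpha$ | $n^{O(s)}$ | yes |
| [ST21] (mixtures) | certifiable moments | $\alpha^{-1/(2s)}$ | $d^{O(s)}/\alpha^{O(1)}$ | $n^{O(1)}$ | yes |
| This paper | Poincaré | $\alpha^{-1/(2s)}$ | $d^s/\alpha$ | $nd^s$ | no |

At the sample size of [KS17], we thus also double the exponent of $\alpha$.

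There is evidence that this exponent is optimal. The construction of [DKS18], symmetrized, gives a distribution containing $\alpha\mathcal N(t,1)$ that matches $2s+1$ Gaussian moments for $t=c_s\alpha^{-1/(2s)}$. Statistical query and SoS lower bounds [DKS17, DKPP24] then indicate that a smaller order of error requires about $d^{s+1}$ samples.

**Remark 1** (Scope). The substance of the results is the case $s\ge2$, where the running time is not linear in the input size $nd$. For even $s$, fast matrix multiplication makes it subquadratic (Remark 2). SoS algorithms have a better dependence on $s$, and they cover all sub-Gaussian distributions [DHPT25], which our method does not.

### 1.2 Technical overview

#### 1.2.1 Prior approaches and their limitations

A multifilter [DKS18, DKK20] finds a function that is spread out on the data but concentrated on the inliers. It cuts the data along this function into overlapping pieces, one of which retains almost all inliers. Linear functions work because their variance on the inliers has a known bound. They give error $\alpha^{-1/2}$.

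Smaller error requires polynomials of higher degree, and their variance depends on the unknown distribution. For example, the variance of $x^2$ under $\mathcal N(\mu,1)$ grows with $\mu$. The algorithm of [DKS18] handles this using the exact Hermite structure of the standard Gaussian. SoS algorithms handle it by making the unknown inliers part of a semidefinite program.

#### 1.2.2 Our techniques

**Heights.** Let $p$ have degree $r$ and $\|\nabla^rp\|=1$. Its height is, roughly,
$$h_p(x)=\max_{0\le j<r}\|\nabla^jp(x)\|^{1/(r-j)}.$$
This function is Lipschitz, because the gradient of the largest term is controlled by the next term. It therefore concentrates at a known scale, wherever the inliers lie. Since $|p|\le h_p^r$, controlling the height also controls the polynomial. We prove that $\widetilde O(d^s)$ samples give this concentration for all heights simultaneously.

**One degree at a time.** To cut along $h_p$, we need it to be small on a constant fraction of the current set. We build polynomial features $a_1,a_2,\dots$ from the data so that the derivatives of $a_r$ are the earlier features. A covariance bound for the earlier features then supplies the required smallness. We reduce the covariance of $a_r$ with the one-shot potential of [DKKLT22].

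**Random cuts.** We draw the cutting threshold from a power law. Both the duplicated points and the lost inliers can then be charged to the deleted points. As a result, the many cuts made within a set cost no logarithmic factor in the error.

### 1.3 Related work

**Mixture models.** Vempala and Wang [VW04] reach separation about $k^{1/4}$ spectrally, for spherical components. Liu and Li [LL22] reach logarithmic separation in polynomial time, for translates of a single known Poincaré distribution without outliers. Our components may all be different and unknown.

**Robust statistics and list-decodable learning.** Random filtering thresholds appear in [DKKLMS17]. The Appell tensors used below, and their variance bound, appear in [KS17, LL22] and follow from the inequalities of [AW15]. Controlling a polynomial through its derivatives is a familiar device in concentration theory [Vu02, AW15]. From [DKKLT22] we take the potential function and the idea of bounding the total size of each layer of the recursion.

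### 1.4 Organization

Section 2 states our deterministic assumption and verifies it for samples. Section 3 proves the concentration of heights. Section 4 gives the multifilter, and Section 5 gives the applications.

## 2 Preliminaries

### 2.1 Notation

**General notation.** We assume $d\ge2$. The letter $C$ denotes a sufficiently large absolute constant, and $\|\cdot\|$ is the Euclidean norm of a vector or tensor. For a multiset $W$, we write $\mathbb E_W$ for the average over $W$ and $\mu(W)$ for its mean. Running times count exact real operations, including drawing uniform and Gaussian variables.

**Tensors.** For symmetric tensors $G$ and $H$ of orders $l\ge i$, let $G[H]$ be their contraction, of order $l-i$. Suppose $\|G\|=1$. Slicing $G$ along its free indices gives
$$\|G[H]\|^2=\sum_\iota w_\iota\langle Q_\iota,H\rangle^2. \tag{1}$$
Here the $Q_\iota$ are unit symmetric tensors and $w$ is a probability vector, both depending only on $G$ and $i$.

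**Appell sequences.** Symmetric tensors $c_0=1,c_1,c_2,\dots$, with $c_l$ of order $l$, define an *Appell sequence*
$$a_l(x)=\sum_{i=0}^l\frac1{i!}\operatorname{Sym}(c_{l-i}\otimes x^{\otimes i}).$$
Differentiating term by term gives, for symmetric $G$ of order $l$,
$$\nabla^j\langle G,a_l(x)\rangle=G[a_{l-j}(x)]. \tag{2}$$
By triangularity, every polynomial of degree $r$ can be written as $\sum_{l\le r}\langle G_l,a_l\rangle$ with symmetric $G_l$.

**Assumption 1.** *There are a subset $S\subseteq T$ with $|S|\ge\alpha n$ and an Appell sequence $(a^*_l)$ such that, for $1\le l\le s$ and all unit symmetric $Q$,*
$$\mathbb E_S\,|\langle Q,a_l^*(x)\rangle|^{2s/l}\le1. \tag{3}$$

We define $\mu^*$ by $a_1^*(x)=x-\mu^*$. The algorithm knows neither $S$ nor $a^*$. For $s=1$, this is the second-moment assumption of [DKKLT22].

### 2.2 Technical tools

**Fact 1** ([JLT20, Lemma 7]). *If $\mathbf A\succeq\mathbf B\succeq\mathbf 0$ and $q\in\mathbb N$, then $\operatorname{Tr}\mathbf B^{q+1}\le\operatorname{Tr}(\mathbf A^q\mathbf B)$.*

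**Fact 2** ([GR07, Theorem 3], for the Euclidean ball). *Let $q\ge2$ and $m\ge3$. Let $Y_1,\dots,Y_m$ be independent copies of a random vector with $\|Y\|\le\kappa$. Then*
$$\mathbb E\sup_{\|v\|\le1}\frac1m\sum_i|\langle v,Y_i\rangle|^q\le2\sup_{\|v\|\le1}\mathbb E|\langle v,Y\rangle|^q+(C\kappa)^q\frac{\log m}m.$$

### 2.3 Samples satisfy the assumption

**Lemma 1.** *Let $\mathcal D$ be $1$-Poincaré with mean $\mu$, and let $\epsilon\in(0,\frac12]$. Draw $m\ge3$ samples, where $m/\log m\ge d^s\log_2^{2s}(1/\epsilon)$. With probability at least $0.99$, some subset $S$ of at least $(1-\epsilon)m$ samples has the following properties.*

1. *After space is shrunk by a factor $Cs$, it satisfies (3), with $\mu^*$ the image of $\mu$.*
2. *$\|\mu(S)-\mu\|\le C\big(s\epsilon^{1-1/(2s)}+\sqrt{d/m}\big)$.*

*Proof.* A Poincaré distribution has all moments. Choose the constants of $a^*$ successively so that $\mathbb E a_l^*(X)=0$ for $l\ge1$. Write $\|\cdot\|_q$ for the $L^q(\mathcal D)$ norm.

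*Population moments.* Let $F$ be a vector-valued polynomial with mean zero, and let $q\ge2$. The Poincaré inequality for $\|F\|^{q/2}$, followed by Hölder's inequality, gives
$$\|F\|_q^2\le\|F\|_{q/2}^2+\tfrac{q^2}4\|\nabla F\|_q^2.$$
Halve the exponent repeatedly until it is at most $2$, and then use $\|F\|_2\le\|\nabla F\|_2$. This yields $\|F\|_q\le q\|\nabla F\|_q$.

By (2), the derivatives of $\langle Q,a_l^*\rangle$ of order less than $l$ have mean zero. Hence, for unit $Q$,
$$\|\langle Q,a^*_l\rangle\|_q\le q^l,\qquad\text{and so}\qquad\|a_l^*\|_q\le q^ld^{l/2}. \tag{4}$$

*Empirical moments.* Put $q_0=\log(400s/\epsilon)\le7s\log_2(1/\epsilon)$. Let $\mathcal G$ be the set on which $\|a^*_l\|\le(eq_0)^ld^{l/2}$ for all $l\le s$. By (4), $\Pr[X\notin\mathcal G]\le\epsilon/400$. Let $S$ consist of the samples in $\mathcal G$. Then $|S|\ge(1-\epsilon)m$, except with probability $1/400$.

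Apply Fact 2 to $Y=a_l^*(X)1_{\mathcal G}(X)$ with $q=2s/l$. Its right side is at most
$$2(2s)^{2s}+(Cq_0)^{2s}d^s\frac{\log m}m\le(Cs)^{2s}.$$
Markov's inequality and a union bound over $l$ prove the first claim, except with probability $1/400$.

*The mean.* The average of $(X-\mu)1_{\mathcal G}(X)$ over the sample has total variance at most $d/m$. Its expectation has norm at most $2s\epsilon^{1-1/(2s)}$, by Hölder's inequality and (4). Chebyshev's inequality proves the second claim, again except with probability $1/400$. ∎

## 3 The height of a polynomial

Call a polynomial $p$ of degree $r\in\{1,\dots,s\}$ *normalized* if $\|\nabla^rp\|=1$. For parameters $B>0$ and $K\ge1$, its *height* is
$$h_p(x)=\max\Big\{B,\ \big(Kp(x)_+\big)^{1/r},\ \max_{1\le j<r}\|\nabla^jp(x)\|^{1/(r-j)}\Big\}.$$

**Lemma 2.** *Under Assumption 1, for every normalized $p$ there is a number $\theta$ with*
$$\mathbb E_S|h_p-\theta|^{2s}\le(3K)^{2s}.$$

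*Proof.* Write $p=\sum_{l\le r}\langle G_l,a^*_l\rangle$, so that $\|G_r\|=1$. By (2),
$$\nabla^jp(x)=G_j+\sum_{i=1}^{r-j}G_{j+i}[a_i^*(x)].$$
Put $f_0=Kp_+$ and $g_0=K(G_0)_+$. For $1\le j<r$, put $f_j=\|\nabla^jp\|$ and $g_j=\|G_j\|$. Define
$$\theta=\max\Big\{B,\max_{0\le j<r}g_j^{1/(r-j)}\Big\},\qquad \xi(x)=\max_{\substack{1\le i\le l\le r\\ G_l\ne0}}\left(\frac{\|G_l[a_i^*(x)]\|}{\|G_l\|}\right)^{1/i}.$$
Since $\|G_l\|\le\theta^{r-l}$ for $1\le l\le r$, we have
$$|f_j(x)-g_j|\le K\sum_{i=1}^{r-j}\theta^{r-j-i}\xi(x)^i. \tag{5}$$

We claim that $|h_p-\theta|\le2K\xi$ everywhere. For the upper bound, (5) gives $f_j\le(\theta+K\xi)^{r-j}$, and hence $h_p\le\theta+K\xi$.

The lower bound is immediate if $\theta=B$ or $\theta\le2K\xi$. Otherwise choose $j$ with $g_j=\theta^{r-j}$. Since $\xi/\theta\le\frac12$, (5) gives $f_j\ge\theta^{r-j}(1-2K\xi/\theta)$. Taking roots gives $h_p\ge\theta-2K\xi$, which proves the claim.

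Finally, apply (1), the convexity of $y\mapsto y^{s/i}$, and (3). They show that each term in the definition of $\xi$ has $2s$-th moment at most $1$ on $S$. Thus $\mathbb E_S\xi^{2s}\le s^2$, and the lemma follows from $2s^{1/s}\le3$. ∎

## 4 Fast higher-degree multifilter

The algorithm builds a tree of subsets of $T$, which we call *cells*. The root is $T$, at depth $0$. A cell at depth $\ell$ uses the parameters
$$K=27\sqrt s,\quad\gamma_\ell=\tfrac1{20s}\big(1-\tfrac1{20s}\big)^\ell,\quad\eta=\frac{\gamma_\ell}{4s},\quad R=\frac{60K}{\eta\,\gamma_\ell^{1/(2s)}},\quad B=sR.$$
Note that $\sum_{\ell\ge0}\gamma_\ell=1$. Since $(1-\frac1{20s})^{-3/2}\le(4/3)^{1/(2s)}$, we also have
$$B=O(s^{7/2})\,(4/3)^{\ell/(2s)}. \tag{6}$$

While a cell is processed, $N$ denotes its initial size and $W$ its current set of points. The set $W$ only shrinks, and processing stops if it becomes empty.

### 4.1 Implementation of Trim

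> **Algorithm 1: Trim$(p)$**
>
> Let $u=h_p-B\ge0$. While $\sum_{x\in W}u(x)^{2s}>NR^{2s}$, perform the following *cut*.
>
> 1. Let $u_{\max}=\max_Wu$. Draw $t\in(0,u_{\max})$ with $\Pr[t\le y]=(y/u_{\max})^{2s}$.
> 2. Declare $\{x\in W:u(x)>(1-\eta)t\}$ a child of the cell.
> 3. Delete from $W$ the points with $u(x)>t$.

Each cut deletes at least one point. Once the values of $u$ are sorted, a cut takes time proportional to the size of its child.

Let $\theta$ be the number from Lemma 2. Call $x\in S$ *endangered* by a cut if $|h_p(x)-\theta|>\eta t/2$.

**Lemma 3.** *Condition on the history before a cut, and let $\rho$ be the expected number of points it deletes.*

1. *The expected size of the child is at most $e^{\gamma_\ell}\rho$.*
2. *Either the child or the new $W$ contains all points of $S\cap W$ that are not endangered.*
3. *The expected number of endangered points is at most $\frac{\gamma_\ell|S|}{100N}\,\rho$.*

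*Proof.* By the loop condition,
$$\rho=\sum_W(u/u_{\max})^{2s}\ge N(R/u_{\max})^{2s}. \tag{7}$$
The expected size of the child is at most $(1-\eta)^{-2s}\rho\le e^{4s\eta}\rho$, which is the first claim.

If $\theta-B\le(1-\eta/2)t$, every deleted point of $S$ is endangered. Otherwise, every point of $S\cap W$ outside the child is endangered. This is the second claim.

A point $x$ is endangered with probability at most $\big(2|h_p(x)-\theta|/(\eta u_{\max})\big)^{2s}$. By Lemma 2 and (7), these probabilities sum to at most
$$|S|\Big(\frac{6K}{\eta R}\Big)^{2s}\frac\rho N=10^{-2s}\,\frac{\gamma_\ell|S|}N\,\rho. \qquad∎$$

### 4.2 Reducing ProcessCell to Trim

Let $\mathsf{Bound}(p)$ be the following operation: subtract from $p$ its median on $W$, and then run $\mathsf{Trim}(p)$ and $\mathsf{Trim}(-p)$. Set
$$q=\lceil s\log_2d\rceil+1,\qquad I=\big\lceil2q\log_2\big(192s(dn)^{2s}\big)\big\rceil,\qquad J=\lceil C\log(snd)\rceil.$$

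> **Algorithm 2: ProcessCell**
>
> 1. Run $\mathsf{Bound}(x_i)$ for each coordinate $i\le d$. Set $c_0=1$.
> 2. For $r=1,\dots,s$:
>    - (a) Let $z(x)$ be the Appell tensor $a_r(x)$ defined by $c_0,\dots,c_{r-1}$ and $c_r=0$, viewed as a vector.
>    - (b) Repeat the following *round* $I$ times. Let $\mathbf M=\frac1N\sum_{W}(z-\mathbb E_Wz)(z-\mathbb E_Wz)^\top$. Compute $P_i=\mathbf M^qg_i$ for independent standard Gaussian vectors $g_1,\dots,g_J$. Run $\mathsf{Bound}(\langle P_i,z\rangle/\|P_i\|)$ for each $P_i\ne0$.
>    - (c) Set $c_r=-\mathbb E_Wz$.
> 3. If $|W|\ge3N/4$, *output* $W$. Otherwise declare $W$ a child.

The matrix $\mathbf M$ is applied to vectors and is never formed. Each $P_i$ lies in its range, so it is a symmetric tensor.

The purpose of stage $r$ is to establish
$$\frac1N\sum_{x\in W}\langle Q,a_r(x)\rangle^2\le\frac{B^{2r}}{4s}\quad\text{for all unit }Q. \tag{$\mathrm I_r$}$$
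Later deletions preserve this property. Put $\beta=B^{2r}/(48s)$.

**Lemma 4.** *Suppose $(\mathrm I_i)$ holds for $1\le i<r$. Let $p=\langle P,z\rangle$ for a unit symmetric $P$ of order $r$, and let $b$ be its median on $W$. During $\mathsf{Bound}(p)$, each score $u$ is positive on at most $3N/4$ points of $W$. Afterwards,*
$$\frac1N\sum_W(p-b)^2\le\beta.$$

*Proof.* Each of $p-b$ and $b-p$ is positive on at most $N/2$ points. For $1\le j<r$, we have $\nabla^jp=P[a_{r-j}]$. By (1), $(\mathrm I_{r-j})$ and Markov's inequality, its norm exceeds $B^{r-j}$ on at most $N/(4s)$ points. At all other points $u=0$. This proves the first claim.

The measure $\frac1N\sum_W\delta_x$ has mass at most $1$. After the two trims, both heights have $L^{2s}$ norm at most $B+R=(1+1/s)B$ under this measure. The same bound then holds for their $L^{2r}$ norms. Therefore
$$\frac1N\sum_W(p-b)^2\le\frac{2(1+1/s)^{2r}B^{2r}}{K^2}\le\frac{2e^2B^{2r}}{729s}\le\beta. \qquad∎$$

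Lemma 4 also covers Step 1, with $r=1$. It shows that after Step 1, the diameter of $W$ is at most $\sqrt{dN}\,B$.

Call a round *successful* if $\frac1J\sum_i\|P_i\|^2\le\frac32\operatorname{Tr}\mathbf M^{2q}$ and, for all $x,y\in W$,
$$\frac1J\sum_i\langle P_i,z(x)-z(y)\rangle^2\ge\frac12\big\|\mathbf M^q(z(x)-z(y))\big\|^2.$$
By standard $\chi^2$ tail bounds, a round fails with probability at most $(n^2+1)e^{-\Omega(J)}$.

**Lemma 5.** *If all rounds are successful, then $(\mathrm I_r)$ holds after stage $r$ for every $r$, and every child has at most $3N/4$ points.*

*Proof.* We induct on $r$. The bound on the children then follows from Lemma 4.

*Initial potential.* Let $p=\langle P,z\rangle$ with $P$ a unit symmetric tensor. For $y\in W$ and $1\le j\le r$, the earlier invariants give $\|\nabla^jp(y)\|\le\sqrt NB^{r-j}$. Taylor's formula and the diameter bound give $|p(x)-p(y)|\le2(dn)^rB^r$ for $x,y\in W$. So at the start of the stage,
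$$\|\mathbf M\|_{\rm op}\le192s(dn)^{2s}\beta.$$

*Potential decrease.* We follow [DKKLT22]. Let $\Phi=\operatorname{Tr}\mathbf M^{2q}$, and use primes for the state after a round. We have $\mathbf M'\preceq\mathbf M$ because $W'\subseteq W$. By Lemma 4, $P_i^\top\mathbf M'P_i\le\beta\|P_i\|^2$ for every $i$. Fact 1 and the success of the round give
$$\operatorname{Tr}\mathbf M'^{\,2q+1}\le\operatorname{Tr}(\mathbf M^{2q}\mathbf M')=\frac{\sum_{x,y\in W'}\|\mathbf M^q(z(x)-z(y))\|^2}{2N|W'|}\le\frac2J\sum_iP_i^\top\mathbf M'P_i\le3\beta\Phi.$$
Splitting the eigenvalues of $\mathbf M'$ at $6\beta$ yields
$$\Phi'\le\tfrac12\Phi+d^s(6\beta)^{2q}.$$
After $I$ rounds, $\Phi\le3d^s(6\beta)^{2q}$. Hence $\|\mathbf M\|_{\rm op}\le12\beta=B^{2r}/(4s)$. Step 2(c) centers $z$, so this is $(\mathrm I_r)$. ∎

The invariants imply a moment bound in every direction.

**Lemma 6.** *Suppose $|W|\ge3N/4$ and $(\mathrm I_1),\dots,(\mathrm I_s)$ hold. Then for every unit vector $v$,*
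$$\mathbb E_W\langle v,x-\mu(W)\rangle^{2s}\le(8sB)^{2s}.$$

*Proof.* The function $\langle v^{\otimes i},a_i(x)\rangle$ is a polynomial $f_i$ in $y=\langle v,x\rangle$, with $f_0=1$ and $f_i'=f_{i-1}$. The invariants give
$$\sum_W\sum_{i=1}^sf_i^2/B^{2i}\le N/4<|W|.$$
So the projection $y_0$ of some point of $W$ satisfies $|f_i(y_0)|\le B^i$ for all $i$. For $|t|\ge3sB$, Taylor's formula gives
$$|f_s(y_0+t)|=\Big|\sum_{i=0}^s\frac{f_i(y_0)\,t^{s-i}}{(s-i)!}\Big|\ge\frac{|t|^s}{s!}\Big(1-\sum_{i\ge1}3^{-i}\Big)=\frac{|t|^s}{2\,s!}.$$
Consequently,
$$\mathbb E_W(y-y_0)^{2s}\le(3sB)^{2s}+4(s!)^2\,\mathbb E_Wf_s^2\le(4sB)^{2s}.$$
Replacing $y_0$ by the mean of $y$ at most doubles the $L^{2s}$ norm. ∎

### 4.3 Full algorithm

> **Algorithm 3: HeightMultifilter$(T,\alpha,s)$**
>
> Run ProcessCell on $T$. Recursively process each child whose size is at least $\alpha n/2$ and at most $\frac34$ of its parent's initial size. Return the means of all output sets.

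**Theorem 4.** *Under Assumption 1, the following holds with probability at least $0.95$. HeightMultifilter runs in time $\widetilde O(nd^s)$ and returns $O(1/\alpha)$ vectors, one of which is within $O(s^{9/2}\alpha^{-1/(2s)})$ of $\mu^*$.*

*Proof.* A processed cell at depth $\ell$ has $N\le(3/4)^\ell n$. In particular, the depth is $O(\log n)$.

*Total size.* Every point of a cell is either deleted once or remains until Step 3. By Lemma 3, the children and output of a cell therefore have expected total size at most $e^{\gamma_\ell}N$. Since $\sum_\ell\gamma_\ell=1$, each layer of the tree has expected total size at most $en$. The same bound holds for all output sets together. Each output set has at least $3\alpha n/8$ points, so the expected list size is at most $8/\alpha$.

*Running time.* In one cell, each of the following takes time $\operatorname{poly}(s)\,Nd^s$:

- computing all features;
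- multiplying $\mathbf M$ by a vector;
- evaluating a height on all points, using (2).

There are $\widetilde O(1)$ such operations. Step 1 takes time $\widetilde O(Nd)$, and each cut is charged to its child. So the expected total time is $\widetilde O(nd^s)$.

By Markov's inequality, the time and list bounds each hold with probability $0.99$. The expected number of rounds is $O(nsI\log n)$. Thus all rounds are successful with probability $0.99$, if the constant in $J$ is large enough.

*Retaining the inliers.* Follow one set through the execution, starting from $T$. At each cut of this set, move to the side given by the second claim of Lemma 3. Only endangered inliers are lost.

Within one cell, the quantities $\rho$ sum to at most $N$ in expectation. By the third claim of Lemma 3, the expected number of inliers lost at depth $\ell$ is at most $\gamma_\ell|S|/100$. So with probability at least $0.98$, fewer than $|S|/2$ inliers are lost in total.

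Suppose this happens and all rounds are successful. The followed set is never too small to be processed, and by Lemma 5 it is never too large. It therefore ends as an output set $W$, at some depth $\ell$, and $A=W\cap S$ has at least $|S|/2$ points.

*Error.* Condition (3) with $l=1$ gives $\|\mu(A)-\mu^*\|\le2^{1/(2s)}$. Lemma 6 and Jensen's inequality give
$$\|\mu(A)-\mu(W)\|\le8sB\Big(\frac{|W|}{|A|}\Big)^{1/(2s)}\le8sB\Big(\frac34\Big)^{\ell/(2s)}\Big(\frac2\alpha\Big)^{1/(2s)}.$$
By (6), this is $O(s^{9/2}\alpha^{-1/(2s)})$. ∎

From now on we abort any run that exceeds the time or list bound.

**Corollary 1.** *In Definition 1, let $\mathcal D$ be $1$-Poincaré with mean $\mu$, and let $n\ge Cs\,d^s\log(d)/\alpha$. In time $\widetilde O(nd^s)$, one can compute a list of $O(1/\alpha)$ vectors. With probability at least $0.9$, one of them is within $O(s^6\alpha^{-1/(2s)})$ of $\mu$.*

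*Proof.* Apply Lemma 1 with $\epsilon=\frac12$. Rescale the data, and apply Theorem 4 with parameter $\alpha/2$. ∎

**Remark 2** (Fast matrix multiplication). Let $s=2b$ be fixed, and let $\phi(x)$ list the monomials of degree at most $b$. Each polynomial of degree at most $s$ is a quadratic form in $\phi(x)$. Evaluating it on a cell is therefore a matrix product with dimensions $N$, $O(d^b)$ and $O(d^b)$. So is the transposed task of computing weighted moments. These two tasks suffice to apply $\mathbf M$.

Heights need the same products. For $j\ge b$, the function $\|\nabla^jp\|^2$ has degree at most $s$. For $j<b$, contract each coefficient tensor with up to $b$ copies of $x$ by one such product, and finish in time $O(d^b)$ per point.

The bound $\omega(1,2,1)\le25/8$ of [Uzn26] thus reduces the time in Corollary 1 to $\widetilde O(nd^{9s/16+o(1)})\le n^{25/16+o(1)}$. For $s=2$, this gives error $O(\alpha^{-1/4})$ in time $\widetilde O(nd^{9/8+o(1)})$.

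## 5 Clustering mixture models and robust mean estimation

### 5.1 Robustly clustering Poincaré mixtures

As in [DKS18, DKKLT22], we assign each point to its nearest hypothesis and discard hypotheses with little support.

**Corollary 2.** *Let $\mathcal M=w_0\mathcal Q+\sum_{i=1}^kw_i\mathcal D_i$, where $\mathcal Q$ is arbitrary and each $\mathcal D_i$ is $1$-Poincaré with mean $\mu_i$. Suppose we are given $\alpha\le\frac12$ and $\Delta\ge Cs^6\alpha^{-1/(2s)}$ such that*
$$w_0\le\alpha/4,\qquad w_i\ge\alpha\ \ (i\ge1),\qquad\|\mu_i-\mu_{i'}\|\ge\Delta\ \ (i\ne i').$$
*From $n=O(sd^s\log(d)\log(1/\alpha)/\alpha)$ samples, in time $\widetilde O(nd^s+d/\alpha^2)$, one can compute a classifier that takes time $\widetilde O(d/\alpha)$ per point. With probability at least $0.9$, it has exactly $k$ labels and, up to relabeling, errs with probability $e^{-\Omega(\Delta)}$ under each $\mathcal D_i$.*

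*Proof.* Run Corollary 1 with parameter $\alpha/2$ on $O(\log(1/\alpha))$ independent batches. Each batch succeeds for a given component with probability at least $0.8$. Let $L$ be the union of the lists, so that $|L|=O(\alpha^{-1}\log(1/\alpha))$. With probability $0.99$, it contains a point $\hat\mu_i$ within $\Delta/40$ of each $\mu_i$. Fix such a list.

*Nearest hypotheses.* Let $X\sim\mathcal D_i$, and let $\nu\in L$ satisfy $\|\nu-\mu_i\|>\Delta/20$. Let $v$ be the unit vector along $\nu-\hat\mu_i$. If $\|X-\nu\|\le\|X-\hat\mu_i\|$, then
$$\langle v,X-\mu_i\rangle\ge\frac{\|\nu-\mu_i\|^2-\|\hat\mu_i-\mu_i\|^2}{2\|\nu-\hat\mu_i\|}\ge\frac\Delta{80}.$$
By (4) with $q=\Delta/(80e)$, this has probability at most $e^{-\Delta/220}$.

So the hypothesis nearest to $X$ is within $\Delta/20$ of $\mu_i$, except with probability $\zeta=|L|e^{-\Delta/220}$. Since $\Delta\ge C(1+\frac12\log(1/\alpha))$, we have $\zeta\le\min\{\alpha/100,e^{-\Delta/440}\}$.

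*Pruning.* Draw $O(\alpha^{-1}\log(1/\alpha))$ fresh samples, and assign each to its nearest hypothesis. Keep $\nu$ if at least an $\alpha/2$ fraction is assigned to hypotheses within $\Delta/10$ of $\nu$.

The expected fraction is at least $0.99\alpha$ if $\nu$ is within $\Delta/20$ of some mean. It is at most $w_0+\zeta\le0.26\alpha$ if $\nu$ is farther than $3\Delta/20$ from every mean. By Chernoff bounds, with probability $0.99$ we keep all hypotheses of the first kind and none of the second.

*Labeling.* Two kept hypotheses are at most $0.3\Delta$ apart if they are near the same mean, and at least $0.7\Delta$ apart otherwise. Grouping them at distance $\Delta/2$ therefore gives exactly $k$ groups. Label a point by the group of its nearest kept hypothesis. This errs with probability at most $\zeta$ under each $\mathcal D_i$. Pruning and grouping take time $\widetilde O(d/\alpha^2)$. ∎

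### 5.2 Robust mean estimation

When outliers are a small minority, the root cell suffices.

**Corollary 3.** *Let $\epsilon<10^{-3}$, and suppose that $n\ge d/\epsilon^2$ and $n/\log n\ge d^s\log_2^{2s}(1/\epsilon)$. Let $T$ be obtained from $n$ samples of a $1$-Poincaré distribution by arbitrarily replacing at most $\epsilon n$ of them. In time $\widetilde O(nd^s)$, one can estimate the mean to error $O(s^6\epsilon^{1-1/(2s)})$ with probability at least $0.9$.*

*Proof.* Let $S_0$ be the set from Lemma 1, and let $S$ consist of its points that were not replaced. Then $|S|\ge(1-2\epsilon)n$. After rescaling by $O(s)$, both sets satisfy (3). Run Steps 1 and 2 of ProcessCell on $T$ without forming children, and return $\mu(W)$.

Consider the cuts made while $|W|\ge0.9n$ and no round has failed. By Lemma 4, the score $u$ vanishes on at least $0.15n$ points of $W$, and hence on at least $0.1n$ points of $S$. Lemma 2 then gives $|\theta-B|\le10K$. It follows that
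$$\mathbb E_Su^{2s}\le(13K)^{2s}\le(R/2)^{2s}.$$
By (7), such a cut deletes at most $\rho/4$ points of $S$ in expectation.

Let $D$ be the total number of points deleted by these cuts. We have shown that $\mathbb ED\le\frac14\mathbb ED+2\epsilon n$. So $D\le100\epsilon n<0.1n$ with probability at least $0.97$.

If this holds and all rounds are successful, these cuts are the only ones, and Lemma 6 applies to $W$. The set $A=W\cap S$ contains a $1-O(\epsilon)$ fraction of both $W$ and $S_0$. Hölder's inequality, applied to $W\setminus A$ and to $S_0\setminus A$, gives
$$\|\mu(W)-\mu(S_0)\|=O\big(sB\,\epsilon^{1-1/(2s)}\big).$$
At the root, $B=O(s^{7/2})$. Undoing the rescaling and using the second claim of Lemma 1 completes the proof. ∎
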